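\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem*{claim*}{Claim}
\numberwithin{equation}{section}

\newcommand{\Sc}{\mathrm{Sc}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Hess}{\mathrm{Hess}\,}
\newcommand{\HH}{\mathbb H}
\newcommand{\V}{\mathcal V}
\newcommand{\E}{\mathcal E}
\newcommand{\bg}{\overline g}

\begin{document}

\title[Dihedral rigidity and hyperbolic volume]{Dihedral rigidity and volume for hyperbolic polyhedra and convex cores}
\author{Claude}
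\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a hyperbolic counterpart of Gromov's dihedral rigidity conjecture in dimension three. A compact hyperbolic $3$-manifold whose boundary is convex and bent along closed geodesics is the unique volume minimizer among metrics with scalar curvature at least $-6$, mean convex faces and no larger dihedral angles. The angles of the model are arbitrary in $(0,\pi)$. We deduce the corresponding sharp volume bound for all ideal and hyperideal polyhedra. The method also gives a scalar-mean rigidity theorem for hyperbolic manifolds with convex boundary of constant negative curvature.
\end{abstract}
\maketitle

\section{Introduction}

This paper establishes a sharp comparison between scalar curvature, mean curvature, dihedral angles and volume for hyperbolic $3$-manifolds with totally geodesic faces (Theorem \ref{thm:main}), and for ideal and hyperideal polyhedra (Theorem \ref{thm:poly}). It extends Perelman's theorem on the minimal volume of closed hyperbolic $3$-manifolds to boundaries with arbitrary convex dihedral angles.

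We first recall the flat theory. We write $\Sc(g)$ for the scalar curvature of a metric $g$, $H_g$ for the mean curvature of a face, and $\theta_{ij}(g)$ for the interior dihedral angle between adjacent faces $F_i$ and $F_j$. The unit sphere in $\mathbb R^3$ has $H=2$. Gromov \cite{Gromov} conjectured that a metric on a convex Euclidean polyhedron is flat if it has $\Sc\geq0$, $H\geq0$ and no larger dihedral angles. Li \cite{Li1} and Brendle \cite{Brendle} proved important cases. The general case is treated by Wang, Xie and Yu \cite{WXY,WXY3}, by Wang and Xie \cite{WX} and by Bi \cite{Bi}. Wang and Xie also recover the angles between all faces, and so deduce Stoker's conjecture for Euclidean polyhedra.

For a hyperbolic polyhedron $(P,g)$ the literal analogue is false: each metric $cg$ with $c>1$ has larger scalar curvature, totally geodesic faces and the same angles. As for closed manifolds, the quantity that can be controlled is the volume. This suggests the following statement.

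\begin{conjecture}\label{conj}
Let $(M,g)$ be a compact connected oriented hyperbolic $3$-manifold with polyhedral boundary, whose faces are totally geodesic and whose dihedral angles are less than $\pi$. If $\bg$ is a smooth metric on $M$ such that
\begin{enumerate}[label=$(\arabic*)$]
\item $\Sc(\bg)\geq\Sc(g)=-6$,
\item $H_{\bg}\geq H_g=0$ on each face, and
\item $\theta_{ij}(\bg)\leq\theta_{ij}(g)$ along each edge,
\end{enumerate}
then $\vol(\bg)\geq\vol(g)$, with equality only if $\bg$ is isometric to $g$.
\end{conjecture}

Our main result settles this when the boundary has no vertices.

\begin{theorem}\label{thm:main}
Conjecture \ref{conj} holds whenever the edges of $M$ are disjoint closed geodesics.
\end{theorem}

These manifolds are exactly the three-dimensional compact convex cores whose bending lamination is a weighted multicurve. The boundary may be compressible, the angles may be obtuse, and nothing is assumed about the metric that $\bg$ induces on the boundary.

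For the second result, let $P$ be a convex polyhedron in the projective model of $\HH^3$, all of whose edges meet $\HH^3$, and all of whose vertices are ideal or hyperideal, that is, lie on or beyond the sphere at infinity \cite{BB}. Every combinatorial type occurs. Cutting off each hyperideal vertex by its polar plane gives the truncated polyhedron $P^\circ\subset\HH^3$, which has finite volume. Let $Q$ be a compact polyhedron obtained combinatorially from $P$ by cutting off \emph{all} vertices.

\begin{theorem}\label{thm:poly}
If $\bg$ is a smooth metric on $Q$ such that
\begin{enumerate}[label=$(\arabic*)$]
\item $\Sc(\bg)\geq-6$,
\item $H_{\bg}\geq0$ on each face of $Q$, and
\item the dihedral angles of $\bg$ are at most those of $P$ along the edges coming from $P$, and at most $\pi/2$ along the other edges,
\end{enumerate}
then $\vol(\bg)\geq\vol(P^\circ)$. Equality holds only if $P$ has no ideal vertex and $(Q,\bg)$ is isometric to $P^\circ$.
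\end{theorem}

We do not prove Conjecture \ref{conj} for general compact polyhedra. The only finite vertices that we can treat are those of Theorem \ref{thm:poly}, where one face is orthogonal to the other two.

Let us describe the earlier work. For closed $M$ the conjecture is a consequence of Perelman's work \cite{KL}. Agol, Storm and Thurston \cite{AST} passed to minimal boundary by doubling. Reflection in the faces, a device used throughout \cite{Gromov}, applies in the same way when all angles have the form $\pi/m$. For other angles, and in particular for obtuse ones, there is no reflection group, and we know of no earlier sharp volume bound. The hyperbolic dihedral rigidity theorems of Li \cite{Li2} and of Chai and Wang \cite{CW} are of a different kind. Their models have horospherical or equidistant faces, and they do not involve the volume.

There is also a result for smooth boundaries, a hyperbolic companion to \cite[Theorem 1.7]{WX}.

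\begin{theorem}\label{thm:smooth}
Let $(M,g)$ be a compact connected oriented hyperbolic $3$-manifold with smooth strictly convex boundary of constant Gauss curvature $k\in(-1,0)$. Let $\bg$ be a smooth metric on $M$, and let $f\colon(\partial M,\bg)\to(\partial M,g)$ be a smooth map homotopic to the identity. If
\begin{enumerate}[label=$(\arabic*)$]
\item $\Sc(\bg)\geq-6$,
\item $H_{\bg}\geq H_g\circ f$, and
\item $f$ is distance-non-increasing,
\end{enumerate}
then $\vol(\bg)\geq\vol(g)$, with equality only if $\bg$ is isometric to $g$.
\end{theorem}

The proofs use no spinors. We compare $\bg$ not with the model $g$, but with a second hyperbolic metric, selected by the conformal structure that $\bg$ induces on the boundary. Perelman's theorem and a quasi-spherical extension \cite{Bartnik,ST,WY} bound $\vol(\bg)$ in terms of the dual volume of this second metric. A minimization over Teichm\"uller space then shows that the model gives the weakest of these bounds.

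Several ingredients have precedents. For spherical boundaries with a fixed induced metric, a comparison of volume and total mean curvature is proved in \cite{SVR}; see also the volume-renormalized mass of \cite{DKM}. Proposition \ref{prop:conformal} is a version of that comparison for higher genus and conformal boundary data. The dual volume has been studied as a function on Teichm\"uller space in \cite{KS,Mazzoli,DS}, and the energy used below in \cite{TV,BMS}. Rounding the edges, and measuring a boundary map by its trace norm, follow Brendle \cite{Brendle}.

Section \ref{sec:smooth} deals with smooth boundaries and proves Theorem \ref{thm:smooth}. Section \ref{sec:dihedral} passes to bent boundaries and proves Theorems \ref{thm:main} and \ref{thm:poly}.

\section{Volume comparison for manifolds with smooth boundary}\label{sec:smooth}

\subsection{Hyperbolic manifolds with convex boundary}
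Throughout this section, $M$ is a compact connected oriented $3$-manifold that admits a hyperbolic metric with smooth strictly convex boundary, and each component of $\Sigma=\partial M$ has genus at least two. Such a metric $g$ extends uniquely to a complete convex cocompact manifold
\[
\widehat M=M\cup\big(\Sigma\times[0,\infty)\big),
\]
where the last coordinate is the distance to $M$. Let $\gamma$ be the induced metric on $\Sigma$ and $B>0$ the shape operator. Then $B$ is a Codazzi tensor, $H=\tr B$, and the Gauss curvature is $K=\det B-1$. The third fundamental form is $\gamma(B\cdot,B\cdot)$, and its curvature is $K/\det B$. The \emph{dual volume} is
\[
\vol^*(g)=\vol(g)-\frac12\int_\Sigma H\,dA .
\]

\begin{theorem}[Schlenker \cite{Schlenker}]\label{thm:schlenker}\mbox{}
\begin{enumerate}[label=$(\alph*)$]
\item Each metric $\gamma$ on $\Sigma$ with $K>-1$ is induced by a hyperbolic metric $g_\gamma$ on $M$ with strictly convex boundary, unique up to isotopy.
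\item Such a hyperbolic metric is also determined by its third fundamental form. The closed geodesics of this form that are contractible in $M$ have length greater than $2\pi$.
\end{enumerate}
\end{theorem}

We use $g_\gamma$ only when $\gamma$ has a fixed constant curvature $k\in(-1,0)$. It then depends smoothly on $\gamma$, up to isotopy, by the infinitesimal rigidity theorem of \cite{Schlenker}; see \cite[Section 1.3.3]{DS}. If $\dot\gamma=\gamma(T\cdot,\cdot)$, the Schl\"afli formula of \cite{RS} gives
\begin{equation}\label{eq:schlafli}
\frac{d}{dt}\vol^*(g_\gamma)=\frac14\int_\Sigma\big(\tr(TB)-H\,\tr\, T\big)\,dA .
\end{equation}

For an arbitrary metric $\bg$, put $\Sc_-=\max(-\Sc,0)$ and
\[
\V(\bg)=\int\big(\Sc(\bg)_-/6\big)^{3/2}\,dv_{\bg}.
\]
If $\Sc(\bg)\geq-6$, then $\V(\bg)\leq\vol(\bg)$, with equality only when $\Sc(\bg)\equiv-6$. All our lower bounds will be proved for $\V$, with no hypothesis on the scalar curvature. At a metric with $\Sc\equiv-6$, the first variation formula for the scalar curvature gives
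\begin{equation}\label{eq:variation}
\frac d{dt}\V(\bg+t\kappa)\Big|_{t=0}=\frac14\int\langle\Ric+2\bg,\kappa\rangle\,dv+\frac14\int_{\partial}\big(2\dot H+\langle A,\kappa\rangle\big)\,dA,
\end{equation}
where $A$ is the second fundamental form of the boundary.

We use Perelman's theorem in the form of the computation of the Yamabe invariant \cite[Section 93]{KL}. If $(Z,g_Z)$ is a closed oriented hyperbolic $3$-manifold, then every metric on $Z$ satisfies
\begin{equation}\label{eq:perelman}
\inf_{\psi\neq0}\ \|\psi\|_{L^6}^{-2}\int_Z\big(8|d\psi|^2+\Sc\,\psi^2\big)\,dv\leq-6\,\vol(g_Z)^{2/3}.
\end{equation}
The next lemma allows us to apply it to manifolds with boundary.

\begin{lemma}\label{lem:close}
Let $W\subset\widehat M$ be a compact domain with smooth strictly convex boundary, and let $\eta>0$. There are a closed oriented hyperbolic manifold $(Z,g_Z)$, a domain $W'\subset Z$ and a finite covering $\pi\colon W'\to W$ such that $g_Z$ is $\eta$-close to $\pi^*g$ in $C^2$.
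\end{lemma}

\begin{proof}
Write $\widehat M=\HH^3/\Gamma$. By Brooks \cite{Brooks}, the convex cocompact group $\Gamma$ has arbitrarily small quasiconformal deformations $\Gamma'$ that lie in a cocompact Kleinian group $\Lambda$. For a small deformation, $W$ embeds in $\HH^3/\Gamma'$ and the induced metric is $\eta$-close to $g$. The group $\Gamma'$ is separable in $\Lambda$ by Agol's theorem \cite{Agol}. By Scott's criterion \cite{Scott}, $W$ therefore embeds in the nonsingular part of $\HH^3/\Lambda'$ for some subgroup $\Lambda'\supset\Gamma'$ of finite index in $\Lambda$. Let $Z$ be a finite manifold cover of $\HH^3/\Lambda'$, and let $W'$ be the full preimage of $W$.
\end{proof}

\subsection{Metrics that are conformal on the boundary}
In this subsection we prove the first of our two inequalities.

\begin{proposition}\label{prop:conformal}
Let $g$ be a hyperbolic metric on $M$ with strictly convex boundary. Let $\bg$ be a smooth metric with $H_{\bg}>0$, and suppose that $g|_\Sigma=\rho^2\,\bg|_\Sigma$ for a function $\rho>0$. Then
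\[
\V(\bg)\geq\vol^*(g)+\frac12\int_\Sigma\rho\,H_{\bg}\,dA_{\bg}.
\]
\end{proposition}

\begin{proof}
Choose a smooth function $\varphi>0$ on $M$ with $\varphi^2=\rho$ and $\partial_\nu\varphi=0$ on $\Sigma$, where $\nu$ is the outer normal of $\bg$. The metric $\widetilde g=\varphi^4\bg$ induces the same boundary metric as $g$, and $H_{\widetilde g}=H_{\bg}/\rho$. Since $\partial_\nu\varphi=0$, conformal invariance holds with no boundary term:
\begin{equation}\label{eq:confinv}
\int_M\big(8|d\psi|^2+\Sc(\widetilde g)\psi^2\big)dv_{\widetilde g}=\int_M\big(8|d(\varphi\psi)|^2+\Sc(\bg)(\varphi\psi)^2\big)dv_{\bg}
\end{equation}
for every smooth function $\psi$.

\emph{Step 1: the extension.} Write $g=dr^2+\gamma_r$ on $\Sigma\times[0,\infty)$, and let $B_r,H_r,K_r$ be the curvatures of the slices. Then $B_r>0$, $H_r=2+O(e^{-2r})$ and $K_r=O(e^{-2r})$, and the area of the slice is $O(e^{2r})$. For a function $u>0$,
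\begin{equation}\label{eq:lapse}
\Sc(u^2dr^2+\gamma_r)=2K_r-\frac{2\Delta_ru}{u}+\frac{2H_r\partial_ru}{u^3}-\frac{2(K_r+3)}{u^2}.
\end{equation}
This equals $-6$ when $u$ solves
\[
H_r\partial_ru=u^2\Delta_ru-(K_r+3)(u^3-u),\qquad u|_{r=0}=H_0/H_{\widetilde g}.
\]
The maximum principle keeps $u$ between two positive constants, so the solution exists for all $r\geq0$, as in \cite{ST,WY}. Since $2(K_r+3)/H_r=3+O(e^{-2r})$, comparison with the ordinary differential equations for $\max u$ and $\min u$ gives $u=1+O(e^{-3r})$. The slices have mean curvature $H_r/u$ in the new metric. Set
\[
m(r)=\frac12\int_\Sigma(u^{-1}-1)H_r\,dA_r-\int_0^r\!\!\int_\Sigma(u-1)\,dA_s\,ds .
\]
Using $\partial_r(H_r\,dA_r)=(2\det B_r+2)\,dA_r$ and the equation for $u$, we find
\[
m'(r)=\frac12\int_\Sigma\det B_r\,\frac{(u-1)^2}{u}\,dA_r\geq0 .
\]
Hence, for large $R$,
\begin{equation}\label{eq:mono}
\int_0^R\!\!\int_\Sigma(u-1)\,dA_r\,dr\leq-m(0)+O(e^{-R}).
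\end{equation}

Choose a function $v(r)$ on $[R,R+2]$ with $v(R)=\max u(R,\cdot)$, with $v=1$ on $[R+1,R+2]$, and with $|v-1|+|v'|=O(e^{-3R})$. Let $g_R$ be the metric on $W=M\cup(\Sigma\times[0,R+2])$ given by $\widetilde g$ on $M$, by $u^2dr^2+\gamma_r$ for $0\leq r\leq R$, and by $v^2dr^2+\gamma_r$ for $r\geq R$. Along $r=0$ and $r=R$ the induced metrics match, and the mean curvature from the inside is at least that from the outside. By \eqref{eq:lapse}, $\Sc(g_R)=-6+O(e^{-3R})$ for $r\geq R$. With \eqref{eq:mono}, this gives
\begin{equation}\label{eq:collar}
\V\big(g_R|_{W\setminus M}\big)\leq\vol(W\setminus M,g)-m(0)+O(e^{-R}).
\end{equation}

\emph{Step 2: closing up.} Fix $R$, and take $Z$, $W'$ and $\pi$ from Lemma \ref{lem:close}. Let $d$ be the degree of $\pi$. Give $Z$ the metric $g'$ that equals $\pi^*g_R$ over the part $r\leq R+1$ of $W$, equals $g_Z$ outside $W'$, and interpolates between $\pi^*g$ and $g_Z$ by a fixed cutoff over $R+1\leq r\leq R+2$. Let $q(\psi)$ be the sum of the integrals of $8|d\psi|^2+\Sc(g')\psi^2$ over the pieces on which $g'$ is smooth. Use \eqref{eq:confinv} over $M$, discard the gradient terms, and apply H\"older's inequality. Because $(\varphi\psi)^6dv_{\bg}=\psi^6dv_{\widetilde g}$, the result is
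\[
q(\psi)\geq-6\,V^{2/3}\|\psi\|_{L^6}^2,
\]
where
\[
V=d\,\Big(\V(\bg)+\V\big(g_R|_{W\setminus M}\big)+O_R(\eta)\Big)+\vol(Z\setminus W',g_Z).
\]

By Miao's smoothing of corners \cite[Proposition 3.1]{Miao}, $g'$ is a uniform limit of smooth metrics $g'_\delta$ that agree with $g'$ outside the $\delta$-neighborhood of the corners and have scalar curvature bounded below independently of $\delta$. This neighborhood has volume $O(\delta)$. So, by H\"older's inequality again,
\[
\int_Z\big(8|d\psi|^2+\Sc(g'_\delta)\psi^2\big)dv_{g'_\delta}\geq(1-o(1))\,q(\psi)-o(1)\|\psi\|_{L^6}^2
\]
uniformly in $\psi$ as $\delta\to0$. Now \eqref{eq:perelman} gives $\vol(g_Z)\leq V$. Cancel the volume of $Z\setminus W'$, divide by $d$, and let $\eta\to0$. We obtain
\[
\vol(W,g)\leq\V(\bg)+\V\big(g_R|_{W\setminus M}\big).
\]
By \eqref{eq:collar}, letting $R\to\infty$ yields $\V(\bg)\geq\vol(g)+m(0)$. Since
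$2m(0)=\int_\Sigma\rho H_{\bg}\,dA_{\bg}-\int_\Sigma H_g\,dA_g$, this is the assertion.
\end{proof}

\subsection{A variational formula for the volume}
The \emph{trace norm} $|L|_{\tr}$ of a linear map between Euclidean planes is the sum of its singular values. For metrics $\gamma$ and $h$ on $\Sigma$, define
\[
\E(\gamma,h)=\inf_N\int_\Sigma|dN|_{\tr}\,dA_\gamma ,
\]
where $N\colon(\Sigma,\gamma)\to(\Sigma,h)$ ranges over the Lipschitz maps homotopic to the identity. The integral is multiplied by $\rho$ pointwise when $\gamma$ is replaced by $\rho^2\gamma$.

Fix $k\in(-1,0)$. For the rest of this subsection, $\gamma$ has constant curvature $k$ and $h$ has constant curvature $k/(k+1)$. We denote by $\mathcal T$ the Teichm\"uller space of such metrics $\gamma$, and by $\ell_\gamma(a)$ the length of the geodesic homotopic to a closed curve $a$.

By the theorem of Labourie and Schoen on minimal Lagrangian maps \cite{Lab92,Schoen}, there is a diffeomorphism $N_0$ isotopic to the identity with $N_0^*h=\gamma(b\cdot,b\cdot)$, where $b$ is a positive self-adjoint Codazzi tensor and $\det b=k+1$. The following facts are essentially contained in \cite{TV,BMS}. We include the short proof.

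\begin{lemma}\label{lem:energy}
We have $\E(\gamma,h)=\int_\Sigma\tr\,b\,dA_\gamma$. For fixed $h$, the function $\E(\cdot,h)$ is continuous and proper on $\mathcal T$. If the simple closed geodesics $a_j$ of $\gamma$ have disjoint collars of widths $w_j$, then
\begin{equation}\label{eq:widths}
\E(\gamma,h)\geq\sum_jw_j\,\ell_h(a_j).
\end{equation}
\end{lemma}

\begin{proof}
Let $N_1$ be a competitor, let $N_t$ be the geodesic homotopy from $N_0$ to $N_1$, and put $e(t)=\int|dN_t|_{\tr}\,dA_\gamma$. In parallel frames along the geodesics, the Jacobi equation gives
\[
dN_t=(1-t)D_0\,dN_0+tD_1\,dN_1 .
\]
Here $D_0$ and $D_1$ are diagonal with entries in $[0,1]$, because $h$ has negative constant curvature. So $e(t)\leq(1-t)e(0)+te(1)$. The bundle isometry $U=dN_0\circ b^{-1}$ is parallel because $b$ is Codazzi. With $Y=\partial_tN_t|_{t=0}$, we get $e'(0)=\int\operatorname{div}(U^{-1}Y)\,dA_\gamma=0$. Hence $e(1)\geq e(0)=\int\tr\,b\,dA_\gamma$.

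A collar of $a_j$ is foliated by equidistant curves, and the image of each has length at least $\ell_h(a_j)$. Integrating over these curves gives \eqref{eq:widths}. Since $\tr\,b=\det b\cdot\tr\,b^{-1}$, we also have $\E(\gamma,h)=\int|dN_0^{-1}|_{\tr}\,dA_h$. The same argument therefore gives $\E(\gamma,h)\geq w\,\ell_\gamma(a)$ whenever $a$ has a collar of width $w$ for $h$. Applying this to finitely many simple closed curves that fill $\Sigma$ proves properness. Continuity holds because nearby points of $\mathcal T$ have almost isometric representatives.
\end{proof}

If $\Sigma$ is compressible, the total mean curvature of $g_\gamma$ is unbounded on $\mathcal T$. We need its growth rate with the sharp constant $2\pi$. Let $\varepsilon\in(0,1)$ be small. For each simple closed geodesic $a$ of length less than $\varepsilon$, let $T_a$ be the union of the curves equidistant from $a$ in its collar that have length at most $\varepsilon$, and let $w(a)$ be the width of $T_a$. By the collar lemma the annuli $T_a$ are disjoint, and their number is bounded in terms of $\Sigma$.

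\begin{lemma}\label{lem:totalH}
For each $\delta>0$ there are $\varepsilon>0$ and $C>0$ such that, for all $\gamma\in\mathcal T$,
\[
\int_\Sigma H_{g_\gamma}\,dA_\gamma\leq C+(2\pi+\delta)\sum_aw(a),
\]
where the sum is over the simple closed geodesics of length less than $\varepsilon$ that are contractible in $M$.
\end{lemma}

\begin{proof}
We work in the complete extension $\widehat M$ of $g_\gamma$. For $U\subset\Sigma$, the outer normal exponential map embeds $U\times(0,1]$ in $\widehat M$. Its image has volume
\begin{equation}\label{eq:shell}
\int_U\int_0^1\big(\cosh^2s+H\sinh s\cosh s+\det B\,\sinh^2s\big)\,ds\,dA .
\end{equation}
Therefore $\int_UH\,dA$ is at most $2/\sinh^2(1)$ times the volume of the $1$-neighborhood of $U$ in $\widehat M$. We apply this to three kinds of sets. Below, $C$ depends only on $\Sigma$, $k$ and $\varepsilon$.

The complement of all the annuli $T_a$ has injectivity radius bounded below and bounded area. It is covered by a bounded number of unit discs, so it contributes at most $C$.

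Suppose that $a$ is not contractible in $M$. Choose points $x_j$ at unit spacing along a geodesic arc that crosses $T_a$ orthogonally. Let $l_j\leq\varepsilon$ be the length of the equidistant curve through $x_j$. These lengths decay geometrically from the ends of the arc towards $a$, so $\sum l_j\leq C$. The curve through $x_j$ has infinite order in $\pi_1M$. Its first $\lfloor1/l_j\rfloor$ powers move a lift of $x_j$ by at most $1$. Hence the ball of radius $3$ about $x_j$ in $\widehat M$ has volume at most $l_j$ times that of a ball of radius $4$ in $\HH^3$. The balls of radius $3$ cover the $1$-neighborhood of $T_a$, so $T_a$ contributes at most $C$.

Finally, suppose that $a$ is contractible in $M$. The $1$-neighborhood of $T_a$ lies in the $(1+\varepsilon)$-neighborhood of a crossing arc of length $w(a)$. In $\HH^3$, the $r$-neighborhood of a curve of length $w$ has volume at most $\pi w\sinh^2r$ plus the volume of an $r$-ball. Indeed, this is an equality for a geodesic segment, and it follows for polygonal curves by adding one segment at a time. So $T_a$ contributes at most
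\[
2\pi\,w(a)\,\frac{\sinh^2(1+\varepsilon)}{\sinh^2(1)}+C .
\]
It remains to choose $\varepsilon$ small in terms of $\delta$.
\end{proof}

We can now prove the second inequality.

\begin{proposition}\label{prop:min}
Let $g$ be a hyperbolic metric on $M$ with strictly convex boundary of constant curvature $k$, and let $h$ be its third fundamental form. Then
\[
\vol^*(g_\gamma)+\tfrac12\,\E(\gamma,h)\geq\vol(g)\qquad\text{for all }\gamma\in\mathcal T .
\]
\end{proposition}

\begin{proof}
Denote the left side by $F(\gamma)$. The length spectrum of $h$ is discrete. So, by Theorem \ref{thm:schlenker}(b), there is $\delta>0$ such that every closed geodesic of $h$ that is contractible in $M$ has length at least $2\pi+2\delta$. Lemma \ref{lem:totalH} and \eqref{eq:widths} give
\[
2F(\gamma)\geq\E(\gamma,h)-\int_\Sigma H_{g_\gamma}\,dA_\gamma\geq\frac{\delta}{2\pi+2\delta}\,\E(\gamma,h)-C .
\]
By Lemma \ref{lem:energy}, $F$ attains its minimum at some $\gamma$. After an isotopy we may assume that $N_0$ is the identity, so $h=\gamma(b\cdot,b\cdot)$. Let $B$ be the shape operator of $g_\gamma$.

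\begin{claim*}
$B=b$.
\end{claim*}

Since $k<0$, we can solve $\Delta\lambda+2k\lambda=\tr(B-b)$. On a surface of curvature $k$, the tensor $\Hess\lambda+k\lambda\,\mathrm{Id}$ is Codazzi. Hence
\[
T=B-b-\Hess\lambda-k\lambda\,\mathrm{Id}
\]
is Codazzi and traceless, and so divergence-free. It follows that there is a path $\gamma_t$ of metrics of curvature $k$ with $\gamma_0=\gamma$ and $\dot\gamma=\gamma(T\cdot,\cdot)$. Taking the identity map as a competitor, we have
\[
F(\gamma)\leq F(\gamma_t)\leq\vol^*(g_{\gamma_t})+\frac12\int_\Sigma\tr\sqrt{\gamma_t^{-1}h}\;dA_{\gamma_t},
\]
with equality at $t=0$. So the right side has derivative zero at $t=0$. By \eqref{eq:schlafli}, this derivative equals
\[
\frac14\int_\Sigma\tr\big(T(B-b)\big)\,dA=\frac14\int_\Sigma|T|^2\,dA ,
\]
where we integrated by parts in the last step. Thus $B-b=\Hess\lambda+k\lambda\,\mathrm{Id}$. At a positive maximum of $\lambda$ we would have $0<B<b$, and at a negative minimum $0<b<B$. Both contradict $\det B=\det b=k+1$. So $\lambda=0$, which proves the claim.

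The third fundamental form of $g_\gamma$ is therefore $h$, and $g_\gamma$ is isometric to $g$ by Theorem \ref{thm:schlenker}(b). The minimum of $F$ is $\vol^*(g_\gamma)+\frac12\int\tr B\,dA=\vol(g)$.
\end{proof}

Let $g$ and $h$ be as in Proposition \ref{prop:min}, and let $\bg$ be any smooth metric with $H_{\bg}>0$. By uniformization there is a metric $\gamma=\rho^2\bg|_\Sigma$ of curvature $k$. Apply Proposition \ref{prop:conformal} to $g_\gamma$, and then Proposition \ref{prop:min}. We obtain
\begin{equation}\label{eq:key}
\V(\bg)\geq\vol(g)+\frac12\Big(\int_\Sigma\rho\,H_{\bg}\,dA_{\bg}-\E(\gamma,h)\Big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
Let $B$ be the shape operator of $g$. As a map from $(\Sigma,\bg)$ to $(\Sigma,h)$, the differential of $f$ has trace norm
\begin{equation}\label{eq:Bdf}
|B\,df|_{\tr}\leq H_g\circ f\leq H_{\bg}.
\end{equation}
Hence $\E(\gamma,h)\leq\int\rho H_{\bg}\,dA_{\bg}$, and \eqref{eq:key} gives $\V(\bg)\geq\vol(g)$. This used only conditions (2) and (3). By (1), $\vol(\bg)\geq\vol(g)$.

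Suppose that equality holds. Then $\Sc(\bg)\equiv-6$, and $\bg$ minimizes $\V$ under variations supported in the interior. By \eqref{eq:variation}, $\Ric=-2\bg$, so $\bg$ is hyperbolic. Moreover, \eqref{eq:Bdf} is an equality everywhere. Since $B>0$ and $\|df\|\leq1$, the map $f$ is a local isometry. Being homotopic to the identity, it is an isometry isotopic to the identity. The boundary of $\bg$ thus has curvature $k>-1$ and positive mean curvature, so it is strictly convex. Theorem \ref{thm:schlenker}(a) shows that $\bg$ is isometric to $g$.
\end{proof}

\section{Dihedral rigidity of hyperbolic manifolds}\label{sec:dihedral}

Let $(M,g)$ be as in Theorem \ref{thm:main}, with nonempty boundary. Denote its edges by $e_i$ and its \emph{exterior} dihedral angles by $\alpha_i\in(0,\pi)$. The intrinsic metric of $\partial M$ is hyperbolic, so each boundary component has genus at least two. Each face is a compact hyperbolic surface with geodesic boundary, and hence $M$ is the convex core of its complete extension $\widehat M$. We write $M^{\mathrm{sm}}$ for the smooth manifold with boundary obtained by rounding the edges. It is identified with $M$ up to isotopy.

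\subsection{The inequality for the convex core}
In this subsection we let $k\to-1$ in \eqref{eq:key} and prove the following theorem.

\begin{theorem}\label{thm:core}
Let $\bg$ be a smooth metric on $M^{\mathrm{sm}}$ with $H_{\bg}>0$, and let $\gamma=\rho^2\bg|_{\partial}$ be the conformal metric of curvature $-1$ on the boundary. Then
\[
\V(\bg)\geq\vol(g)+\frac12\Big(\int_\partial\rho\,H_{\bg}\,dA_{\bg}-\sum_i\alpha_i\,\ell_\gamma(e_i)\Big).
\]
\end{theorem}

By Labourie \cite{Lab91}, $\widehat M\setminus M$ is foliated by strictly convex surfaces $S_k$ of constant curvature $k\in(-1,0)$, which converge to $\partial M$ as $k\to-1$. Let $M_k\supset M$ be the domain bounded by $S_k$, and let $h_k$ be the third fundamental form of $S_k$. Let $r\colon\widehat M\to M$ be the nearest point retraction. Each normal ray from $M$ meets $S_k$ exactly once, so $r_k=r|_{S_k}$ is a $1$-Lipschitz map onto $\partial M$. It is a homotopy equivalence, and we use it to mark $S_k$. The next lemma is related to the convergence results of \cite{Belraouti,BMS}; we give a direct proof.

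\begin{lemma}\label{lem:limit}
For every hyperbolic metric $\gamma$ on $\partial M$,
\[
\limsup_{k\to-1}\E(\gamma,h_k)\leq\sum_i\alpha_i\,\ell_\gamma(e_i).
\]
\end{lemma}

\begin{proof}
We first show that, for every closed set $U\subset\partial M$,
\begin{equation}\label{eq:measure}
\limsup_{k\to-1}\int_{r_k^{-1}(U)}H\,dA\leq\sum_i\alpha_i\,\mathrm{length}(U\cap e_i).
\end{equation}
Let $\Omega_k$ be the outer normal shell of height $1$ over $r_k^{-1}(U)\subset S_k$. The area of $r_k^{-1}(U)$ is at least that of $U$. So, by \eqref{eq:shell},
\[
\vol(\Omega_k)\geq\mathrm{area}(U)\int_0^1\cosh^2s\,ds+\frac{\sinh^2(1)}2\int_{r_k^{-1}(U)}H\,dA .
\]
The shell $\Omega=\{y:r(y)\in U,\ 0<d(y,M)\leq1\}$ has volume
\[
\vol(\Omega)=\mathrm{area}(U)\int_0^1\cosh^2s\,ds+\frac{\sinh^2(1)}2\sum_i\alpha_i\,\mathrm{length}(U\cap e_i).
\]
The retractions onto $M_k$ converge to $r$ uniformly on compact sets. Hence, for any $\eta>0$ and $k$ near $-1$, $\Omega_k$ lies in the shell of height $1+\eta$ over the $\eta$-neighborhood of $U$. As $U$ is closed, $\limsup\vol(\Omega_k)\leq\vol(\Omega)$. This proves \eqref{eq:measure}.

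Choose disjoint collars $A_i=\{|t|\leq a\}$ of the edges in $\partial M$, with Fermi coordinates $(s,t)$ for the intrinsic metric. Let $G$ be the complement of the smaller collars $\{|t|<a/2\}$. Over $G$, the map $r_k$ has a smooth inverse $\sigma_k$. The convex surfaces $S_k$ converge to the totally geodesic faces near $G$, so their tangent planes converge as well, and $\|d\sigma_k\|\leq2$ for $k$ near $-1$. The Jacobian of $\sigma_k$ is at least $1$. Measuring the target by $h_k$, we get from \eqref{eq:measure}
\begin{equation}\label{eq:faces}
\int_G|d\sigma_k|_{\tr}\,dA\leq2\int_{\sigma_k(G)}H\,dA=o(1).
\end{equation}
By Fubini's theorem there is $t_k\in[a/2,a]$ such that, in each $A_i$, the two curves $c^\pm(s)=\sigma_k(s,\pm t_k)$ have $h_k$-length $o(1)$.

The function $s\circ r_k$ is $1$-Lipschitz on $r_k^{-1}(A_i)$. Its level sets are arcs, cut out of $S_k$ by the planes orthogonal to $e_i$. The $h_k$-length of an arc is at most the integral of $H$ along it. By the coarea formula and \eqref{eq:measure}, one of these arcs has $h_k$-length at most $\alpha_i+o(1)$. Since $c^+$ and $c^-$ are short, it follows that for \emph{every} $s$ the $h_k$-geodesic from $c^-(s)$ to $c^+(s)$ that is homotopic to the level arc has length at most $\alpha_i+o(1)$.

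Now fix a small $\beta>0$. After an isotopy of $\gamma$, we may assume that each $e_i$ is a $\gamma$-geodesic, that $A_i$ is its $\beta$-neighborhood, and that the Fermi coordinates $(s',t')$ of $\gamma$ are constant multiples of $(s,t)$. Define $N_k=\sigma_k$ outside the annuli $\{|t|<t_k\}$. On these annuli, let $N_k(s,\cdot)$ run through the geodesics just described with constant speed. The map $N_k$ is Lipschitz and compatible with the markings. Its energy outside the annuli is $o(1)$ by \eqref{eq:faces}. On an annulus, $\gamma=dt'^2+\cosh^2t'\,ds'^2$, and
\[
|dN_k|_{\tr}\,dA_\gamma\leq\big(|\partial_{t'}N_k|\cosh\beta+|\partial_{s'}N_k|\big)\,ds'\,dt' .
\]
The first term integrates to at most $(\alpha_i+o(1))\,\ell_\gamma(e_i)\cosh\beta$. Since $h_k$ is negatively curved, $|\partial_{s'}N_k|\leq|\partial_{s'}c^+|+|\partial_{s'}c^-|$, so the second term integrates to $o(1)$. Let $k\to-1$ and then $\beta\to0$.
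\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:core}]
Apply \eqref{eq:key} to the model $M_k$ and the boundary metric $\gamma/|k|$, which has curvature $k$. Since $\vol(M_k)\geq\vol(g)$, we obtain
\[
\V(\bg)\geq\vol(g)+\frac1{2\sqrt{|k|}}\Big(\int_\partial\rho\,H_{\bg}\,dA_{\bg}-\E(\gamma,h_k)\Big).
\]
The theorem follows from Lemma \ref{lem:limit}.
\end{proof}

\subsection{Rounding the edges}\label{sec:round}
We now turn the dihedral angles of $\bg$ into mean curvature.

\begin{proposition}\label{prop:ineq}
Let $\bg$ be a smooth metric on $M$ that satisfies conditions $(2)$ and $(3)$ of Conjecture \ref{conj}. Let $\overline\alpha_i\geq\alpha_i$ be the minimum of its exterior dihedral angle along $e_i$. Then there is $c=c(\bg)>0$ such that
\[
\V(\bg)\geq\vol(g)+c\sum_i(\overline\alpha_i-\alpha_i).
\]
\end{proposition}

\begin{proof}
Extend $\bg$ and the faces slightly beyond $M$. Near an edge, $M=\{u_1\leq0,\ u_2\leq0\}$, where $u_1$ and $u_2$ are the signed distances to the two faces.

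There is a smooth function $w$ whose outer normal derivative is positive on every face. To construct it, take $w=u_1+u_2$ near the edges. Then add a function that vanishes on the boundary, is supported away from the edges, and has a sufficiently large normal derivative on the rest of the boundary. The metrics $e^{2\tau w}\bg$ have the same angles as $\bg$, have $H>0$ for $\tau>0$, and converge smoothly to $\bg$ as $\tau\to0$. The constant $c$ found below is uniform under such perturbations. So we may assume that $H_{\bg}>0$ on the closed faces.

Fix a smooth even function $\chi$ with $\chi(t)=|t|$ for $|t|\geq1$ and $\chi''>0$ on $(-1,1)$. Near each edge, replace $M$ by $\{u\leq0\}$, where
\begin{equation}\label{eq:round}
u=\frac{u_1+u_2}2+\varepsilon\,\chi\Big(\frac{u_1-u_2}{2\varepsilon}\Big).
\end{equation}
This defines a domain $M_\varepsilon\subset M$ with smooth boundary. The boundary differs from $\partial M$ only in annular strips $\Sigma_i=\{u=0,\ |u_1-u_2|\leq2\varepsilon\}$, of area $O(\varepsilon)$. With $p=(1+\chi')/2$, we have
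\begin{align*}
\nabla u&=p\nabla u_1+(1-p)\nabla u_2,\\
\Hess u&=p\,\Hess u_1+(1-p)\Hess u_2+\frac{\chi''}{4\varepsilon}\,d(u_1-u_2)^2 .
\end{align*}
Let $X$ be the component of $\nabla(u_1-u_2)$ tangent to $\Sigma_i$. Both $|X|$ and $|\nabla u|$ are bounded above and below, because $\nabla u_1$ and $\nabla u_2$ are independent. The mean curvature of $\Sigma_i$ is
\begin{equation}\label{eq:Hstrip}
H=\frac{\chi''\,|X|^2}{4\varepsilon|\nabla u|}+O(1).
\end{equation}
When $p$ is close to $0$ or $1$, the bounded term is close to the mean curvature of a face, and is therefore positive. Elsewhere $\chi''$ is bounded below, and the first term dominates. So $H>0$ on $\partial M_\varepsilon$ for small $\varepsilon$.

Let $\vartheta$ be the angle from $\nabla u_1$ to $\nabla u$. It is a smooth function of the base point and of $p$, with $|\partial_p\vartheta|=|X|/|\nabla u|$. The gradient of $p$ along $\Sigma_i$ is $\chi''X/(4\varepsilon)$. Comparing with \eqref{eq:Hstrip}, we see that the gradient of $\vartheta$ along $\Sigma_i$ satisfies
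\begin{equation}\label{eq:theta}
|\nabla\vartheta|\leq H+C ,
\end{equation}
with $C$ independent of $\varepsilon$.

Let $\gamma_\varepsilon=\rho^2\bg|_{\partial M_\varepsilon}$ be the conformal hyperbolic metric. The function $\vartheta$ vanishes on one boundary circle of $\Sigma_i$ and is at least $\overline\alpha_i-o(1)$ on the other. So almost every intermediate level set contains a closed curve homotopic to $e_i$. By the coarea formula,
\begin{equation}\label{eq:coarea}
\int_{\Sigma_i}\rho\,|\nabla\vartheta|\,dA\geq(\overline\alpha_i-o(1))\,\ell_{\gamma_\varepsilon}(e_i).
\end{equation}
By Gauss--Bonnet, $\int\rho^2\,dA$ is a topological constant. Hence $\int_{\Sigma_i}\rho\,dA=O(\sqrt\varepsilon)$ by the Cauchy--Schwarz inequality.

Near an edge, the surfaces $\partial M_\varepsilon$ are uniformly Lipschitz graphs over $u_1-u_2$ and the coordinate along the edge. So they are uniformly bi-Lipschitz to $\partial M$, and the metrics $\gamma_\varepsilon$ stay in a compact subset of Teichm\"uller space. In particular, the lengths $\ell_{\gamma_\varepsilon}(e_i)$ are bounded above, and are bounded below by some $2c>0$. Together with \eqref{eq:theta} and \eqref{eq:coarea}, this gives
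\begin{equation}\label{eq:rounded}
\int_{\partial M_\varepsilon}\rho H\,dA\geq\sum_i\overline\alpha_i\,\ell_{\gamma_\varepsilon}(e_i)-o(1).
\end{equation}
Since $\V(\bg)\geq\V(\bg|_{M_\varepsilon})$, Theorem \ref{thm:core} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The inequality follows from Proposition \ref{prop:ineq} and $\V(\bg)\leq\vol(\bg)$. Suppose that $\vol(\bg)=\vol(g)$. Then $\Sc(\bg)\equiv-6$, we have $\overline\alpha_i=\alpha_i$ for all $i$, and $\bg$ minimizes $\V$ among the metrics that satisfy (2) and (3). By \eqref{eq:variation}, applied to variations supported in the interior, $\bg$ is hyperbolic.

\begin{claim*}
The faces of $\bg$ are totally geodesic.
\end{claim*}

We use variations supported near an interior point $x$ of a face, which leave the angles unchanged. If $\kappa=\phi\,\bg$ with $\phi=0$ on the boundary, then $\dot H=\partial_\nu\phi$. If $H(x)>0$, such variations are admissible for both signs of $t$, and this contradicts \eqref{eq:variation}. So $H\equiv0$.

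Now let $\kappa$ be arbitrary. By adding a term $\phi\,\bg$ as above, we arrange that $\dot H=0$ without changing $\kappa$ on the boundary. Choose $\phi'$ with $\phi'=0$ and $\partial_\nu\phi'\geq0$ on the boundary, and with $\partial_\nu\phi'$ large on the support of $\kappa$. The metrics $(1+t^2\phi')(\bg+t\kappa)$ have $H\geq0$ for all small $t$ of either sign. So \eqref{eq:variation} gives $\int\langle A,\kappa\rangle\,dA=0$, and $A=0$. This proves the claim.

It follows that the edges of $\bg$ are closed geodesics and that the exterior angle along $e_i$ is constant, hence equal to $\alpha_i$. Thus $(M,\bg)$ and $(M,g)$ are convex cores with the same bending lamination, which is supported on closed curves. They are isometric by the uniqueness theorem of Bonahon and Otal \cite{BO}, or by Mostow rigidity for the double if there are no edges.
\end{proof}

\subsection{Ideal and hyperideal polyhedra}
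We deduce Theorem \ref{thm:poly} from Theorem \ref{thm:core} by doubling. Call the faces $T_a$ of $Q$ that replace the vertices of $P$ the \emph{caps}, and call the others \emph{side faces}. The caps are pairwise disjoint. The double $M$ of $Q$ along the caps is a handlebody, and each edge of $P$ doubles to a closed curve $e_i\subset\partial M$. Let $\alpha_i$ be the corresponding exterior angle of $P$.

\begin{proof}[Proof of Theorem \ref{thm:poly}]
We first show that every smooth metric $\bg'$ on $M^{\mathrm{sm}}$ with $H>0$ satisfies
\begin{equation}\label{eq:double}
\V(\bg')\geq2\,\vol(P^\circ)+\frac12\Big(\int_\partial\rho H\,dA-\sum_i\alpha_i\,\ell_\gamma(e_i)\Big).
\end{equation}
If $P$ has no ideal vertex, then $P^\circ$ is compact and its caps are orthogonal to its side faces. Its double is a manifold as in Theorem \ref{thm:main}, and \eqref{eq:double} is Theorem \ref{thm:core}. In general, the parametrization of Bao and Bonahon \cite{BB} gives, for small $s>0$, polyhedra $P_s$ of the same combinatorial type with exterior angles $\alpha_i+s$ and only hyperideal vertices, and $P_s\to P$ as $s\to0$. By Fatou's lemma, $\liminf\vol(P_s^\circ)\geq\vol(P^\circ)$. So \eqref{eq:double} follows by letting $s\to0$ with $\bg'$ fixed.

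Next, let $\bg$ be a metric on $Q$ that satisfies (2) and (3). We prove that $\V(\bg)\geq\vol(P^\circ)$. Since $\V$ is continuous in the $C^2$ topology, we may make two small perturbations.

First, we may assume that $H>0$ on all closed faces. This is done by a conformal change as in Section \ref{sec:round}. The function $w$ is now chosen first near the vertices, where the three normals are independent. It is then corrected along the edges by multiples of $u_1+u_2$, and finally along the faces.

Second, we may assume that the angles along the boundary of each cap are strictly less than $\pi/2$. Choose a vector field $Y$ that is supported near the cap, tangent to the side faces, and outward pointing along the cap. Choose a vector field $Y'$ that is tangent to the cap and, along the boundary of the cap, points out of the side faces. Replace the dual metric $\bg^{-1}$ by $\bg^{-1}-\tau(Y\otimes Y'+Y'\otimes Y)$ with $\tau>0$ small. This strictly decreases the angles along the boundary of the cap. It does not change the angles between side faces, and it preserves $H>0$.

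Round the edges between side faces by \eqref{eq:round}, with a small parameter $\varepsilon$. The side faces merge into one smooth surface $\Sigma'$ with $H>0$, and \eqref{eq:theta} holds on the strips. The normal of $\Sigma'$ is a positive combination of $\nabla u_1$ and $\nabla u_2$, so $\Sigma'$ still meets the caps at angles less than $\pi/2$.

Now double along the caps, using Fermi coordinates $(x,t)$ near them. The caps are mean convex. So Miao's smoothing \cite{Miao} gives metrics $\bg_\delta$ on the double that are uniformly Lipschitz, converge uniformly to the doubled metric, agree with it for $|t|\geq\delta$, and have scalar curvature bounded below. Hence $\V(\bg_\delta)\leq2\V(\bg)+o(1)$ as $\delta\to0$.

Let $u'(x,t)$ be the signed distance to $\Sigma'$ in the slightly extended polyhedron, with $t\geq0$ on $Q$. Since the angles along the caps are acute, $\partial_tu'>0$. Near $\Sigma'\cap T_a$, the double is therefore $\{u'(x,t)\leq0,\ u'(x,-t)\leq0\}$. Round this edge by \eqref{eq:round}, applied to these two functions, with a parameter $\varepsilon'$ such that $\delta\ll\varepsilon'\ll\varepsilon$. The argument following \eqref{eq:Hstrip} again gives $H>0$. Indeed, the Hessians of both functions with respect to $\bg_\delta$ are bounded independently of $\delta$, and where $p$ is close to $0$ or $1$ we have $|t|>\delta$. We obtain a metric $\bg'$ on $M^{\mathrm{sm}}$ with $H>0$ and $\V(\bg')\leq2\V(\bg)+o(1)$.

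The new boundary is uniformly bi-Lipschitz to the double of $\Sigma'$, by a map that is the identity outside a set of area $O(\varepsilon')$. Through this map, the doubled strips become annuli around the curves $e_i$, and the doubled functions $\vartheta$ become Lipschitz functions on them. Thus \eqref{eq:coarea} holds with $\overline\alpha_i$ replaced by $\alpha_i$. Inequality \eqref{eq:theta} holds outside the set of area $O(\varepsilon')$. On that set $|\nabla\vartheta|\leq C(\varepsilon)$, so by Cauchy--Schwarz it contributes at most $C(\varepsilon)\sqrt{\varepsilon'}$ to $\int\rho|\nabla\vartheta|\,dA$. As in \eqref{eq:rounded}, we conclude that
\[
\int_\partial\rho H\,dA\geq\sum_i\alpha_i\,\ell_\gamma(e_i)-o(1)
\]
as $\delta$, $\varepsilon'$ and $\varepsilon$ tend to zero in this order. By \eqref{eq:double}, $\V(\bg)\geq\vol(P^\circ)$. With condition (1), this gives $\vol(\bg)\geq\vol(P^\circ)$.

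Finally, suppose that equality holds. The variational argument in the proof of Theorem \ref{thm:main} shows that $\bg$ is hyperbolic with totally geodesic faces. So $(Q,\bg)$ is a compact convex polyhedron in $\HH^3$ with trivalent vertices. Such polyhedra are determined by their dihedral angles, and are locally parametrized by them \cite{RH}. If one of the inequalities in (3) were strict, we could increase that angle slightly and keep the others fixed. By the Schl\"afli formula the volume would decrease, contradicting the inequality just proved. So all the inequalities in (3) are equalities.

Each cap is then a hyperbolic polygon whose exterior angles are the numbers $\alpha_i$ at the corresponding vertex of $P$. Their sum exceeds $2\pi$, so that vertex is not ideal. Thus $P^\circ$ is compact and has the same dihedral angles as $(Q,\bg)$, and the two polyhedra are isometric.
\end{proof}

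\end{document}
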